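\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\rl}{{\mathbb{R}}}
\newcommand{\cx}{{\mathbb{C}}}
\newcommand{\e}{\varepsilon}
\renewcommand{\bar}{\overline}
\let\del=\partial
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}
\newtheorem{propos}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[Domains with noncompact automorphism group]{Smoothly bounded domains in $\mathbb C^2$ with noncompact automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a bounded domain in $\cx^2$ with $C^\infty$ boundary and noncompact automorphism group is biholomorphic to $\{|z|^{2m}+|w|^2<1\}$. Neither pseudoconvexity nor finite type is assumed. This settles the Greene--Krantz conjecture in dimension two in its general form. One of the tools is a Hopf-type estimate for proper holomorphic maps between arbitrary smoothly bounded domains in $\cx^n$.
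\end{abstract}

\maketitle

\section{Introduction and main results}

Our main result classifies the smoothly bounded domains in $\cx^2$ whose group of holomorphic automorphisms is not compact.

\begin{thm}\label{t.1}
Let $D\subset\cx^2$ be a bounded domain with $C^\infty$ boundary. If $\Aut(D)$ is noncompact, then $D$ is biholomorphic to $E_m=\{|z|^{2m}+|w|^2<1\}$ for some integer $m\ge1$.
\end{thm}

In particular $D$ is pseudoconvex, so by Bell's theorem \cite{Be} the biholomorphism extends to a diffeomorphism of the closures. Hence $\del D$ is of finite type at every point.

Greene and Krantz \cite{GK} conjectured that the orbits of $\Aut(D)$ on a smoothly bounded domain can accumulate only at boundary points of finite type; see the survey \cite{IK}. Theorem~\ref{t.1} proves this in $\cx^2$. Its conclusion was known in the following cases:
\begin{enumerate}
\item[(1)] an orbit accumulates at a strictly pseudoconvex point (Wong \cite{W}, Rosay \cite{R});
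\item[(2)] $D$ is pseudoconvex and of finite type (Bedford--Pinchuk \cite{BP88,BP91}, Berteloot--C\oe ur\'e \cite{BC});
\item[(3)] $\del D$ is real analytic (Bedford--Pinchuk \cite{BP98}).
\end{enumerate}
Partial results are due to Krantz \cite{Kr} and Zimmer \cite{Z} for convex domains, to Liu \cite{L1,L2}, and to Kim and Ninh \cite{KN} for tangential vector fields at points of infinite type. We do not treat dimensions $n\ge3$, where such domains need not be pseudoconvex \cite{IK}.

The proofs of (2) and (3) produce a parabolic vector field by scaling, and then study it at a boundary fixed point. Both steps use finite type. The second also needs boundary regularity of automorphisms, which comes from subelliptic estimates in (2) and from the extension theorem of Diederich and Pinchuk \cite{DP} in (3). We keep the idea of a parabolic field, but construct the field without a scaling limit and prove its smoothness directly.

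The starting point is the Hopf lemma. Pinchuk and Shafikov \cite{PS} showed how the Hopf lemma, applied to the Diederich--Fornaess exhaustion function \cite{DF}, can replace subelliptic estimates in the theory of proper maps. That function exists only on pseudoconvex domains. We construct a substitute on every smoothly bounded domain, and obtain also the following estimate.

\begin{thm}\label{t.2}
Let $f:D\to D'$ be a proper holomorphic map between bounded domains in $\cx^n$ with smooth boundaries. Then there are $c,C>0$ such that for all $q\in D$
$$
C^{-1}\,{\rm dist}(q,\del D)^{1/c}\le{\rm dist}(f(q),\del D')\le C\,{\rm dist}(q,\del D)^{c}.
$$
\end{thm}

\section{Background: envelopes, boundary curves and positive vector fields}

Smooth means $C^\infty$. We write $\delta$ for the distance to $\del D$, and $r$ for a smooth defining function that is \emph{positive} in $D$. The notation $\lesssim$ and $\approx$ means up to constant factors.

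We use Cartan's theorems freely. The group $\Aut(D)$ is a Lie group acting properly, and the same holds for coverings of $D$. Isotropy groups are compact and linearizable. A divergent sequence in $\Aut(D)$ has a subsequence converging to a holomorphic map $\phi:D\to\del D$, which we call a \emph{limit map}.

Let $K_0\subset D$ be a closed ball. Positive superharmonic functions $v$ on $D$ with $\min_{K_0}v\approx1$ are bounded in $L^1_{loc}$ and satisfy $v\gtrsim\delta$, by the Harnack and Hopf inequalities.

Let $\hat D$ be the envelope of holomorphy of $D$, a Stein Riemann domain \cite{JP}, and let $d$ be its boundary distance restricted to $D$. Then $\delta\le d\lesssim1$, the function $-\log d$ is plurisubharmonic, and $d$ is $1$-Lipschitz along segments in $D$. The germ at $q$ of a bounded holomorphic function on $D$ extends, with the same bound, to the ball $B(q,d(q))$.

Now let $n=2$. A complex curve in $\del D$ solves the smooth equation $dw=-(r_z/r_w)\,dz$. By uniqueness for this equation, a nonconstant holomorphic map from a connected manifold into $\del D$ takes values in a unique maximal connected, injectively immersed complex curve $L\subset\del D$. We call $L$ a \emph{leaf}.

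If $a\in\del D$ is of infinite type, then $\del D$ contains a unique smooth formal curve through $a$. For every $N$ there are \emph{adapted} holomorphic coordinates $Z=(z,w)$ centred at $a$ in which
\begin{equation}\label{e.inf}
r=\Re(w\,n(z))+O(|w|^2+|z|^N),\qquad n(0)=1.
\end{equation}
If $a$ is of finite type $k$, give $z,w$ the weights $1/k$ and $1$. In suitable coordinates
\begin{equation}\label{e.fin}
r=\Re w-H(z)+\text{terms of weight}>1,
\end{equation}
where $H\ne0$ is a homogeneous polynomial of degree $k$ without harmonic terms.

A holomorphic vector field $X$ on $D$ is called \emph{positive} if its flow $S_\tau$ is defined on $D$ for all complex $\tau$ with $\Re\tau\ge0$. Then the maps $S_{it}$, $t\in\rl$, are automorphisms, and by Cauchy's estimate
\begin{equation}\label{e.decay}
|X\circ S_\tau|\lesssim1/\Re\tau.
\end{equation}
The flow extends to $\hat D$, where the orbit of $q$ is defined on a maximal half-plane $\Re\tau>-b(q)$. The domain of the flow is identified with its graph, which is closed in $\hat D\times\cx\times\hat D$ and hence Stein. So $b:D\to(0,\infty]$ is plurisuperharmonic, or identically infinite; cf.\ Forstneri\v c \cite{F}. Therefore
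\begin{equation}\label{e.b}
|X|\lesssim1/b\lesssim1/\delta.
\end{equation}
Suppose $X$ has no zeros in $D$, so that $b$ is finite. In local coordinates at a boundary point with $r_w(0)>0$, superharmonicity of $b(0,\cdot)$ gives
\begin{equation}\label{e.julia}
\min_{|w-s|\le s/4}b(0,w)\lesssim1/s\qquad(s\to0^+).
\end{equation}

\section{Proof of Theorem~\ref{t.2}}

The next lemma adapts to the envelope a construction used by Demailly \cite{De} and Harrington \cite{H} for pseudoconvex Lipschitz domains.

\begin{lem}\label{l.psh}
On a smoothly bounded domain $D\subset\cx^n$ there is a plurisubharmonic function $u$ with $-u\approx d^{\,\eta}$ for some $\eta>0$.
\end{lem}

\begin{proof}
Cover $\bar D$ by finitely many small balls. On each ball near $\del D$ choose a constant inward vector $e_i$, and on the others put $e_i=0$. For $0<s\le s_0$ we have $d(q+se_i)\approx d(q)+s$. Indeed, near $\del D$ the left side lies between $\max(cs,\,d(q)-s)$ and $d(q)+s$.

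The plurisubharmonic functions $-\log d(q+se_i)$ thus differ by a bounded amount on overlaps. Add fixed multiples of cut-off functions, take the maximum, and add a large multiple of $|q|^2$ and a constant. This gives plurisubharmonic functions $v_s$ on $D$ with
$$
-C-\log(1+d/s)\le v_s\le-\log(1+d/s),
$$
where $C$ does not depend on $s$.

Let $\log\Lambda>2C+3$, $s_k=s_0\Lambda^{-k}$ and $u_k=2^{-k}(v_{s_k}-1)$. On $\{d=s_{k-1}\}$ we have $u_k<u_{k-1}$. Hence the maximum $u$ of $u_0$ and of those $u_k$ for which $d<s_{k-1}$ is plurisubharmonic. Where $s_{k+1}\le d<s_k$ it satisfies $-2^{-k}(C+2)\le u\le-2^{-k-1}$. So the lemma holds with $\eta=\log2/\log\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.2}]
Primes refer to $D'$. The map $f$ extends boundedly to $B(q,d(q))$, and it tends to $\del D'$ along the shortest segment from $q$ to $\del D$. Hence
\begin{equation}\label{e.seg}
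\delta'(f(q))\lesssim\delta(q)/d(q).
\end{equation}
The maximum of $u$ over the fibres of $f$ is negative and plurisubharmonic on $D'$, so $d(q)^\eta\gtrsim\delta'(f(q))$ by the Hopf lemma. With \eqref{e.seg} this gives the upper estimate.

The Hopf lemma for $u'\circ f$ gives $d'(f(q))^{\eta'}\gtrsim\delta(q)$. Each coordinate of $f^{-1}$ is a root of a monic polynomial of degree $m=\deg f$ with bounded holomorphic coefficients. Follow a continuous branch of $f^{-1}$ from $q$ along the shortest segment from $f(q)$ to $\del D'$. H\"older continuity of roots gives $\delta(q)^m\lesssim(\delta'/d')(f(q))$, and the lower estimate follows.
\end{proof}

\section{Proof of Theorem~\ref{t.1}}

From now on $D\subset\cx^2$. The theorem follows from four propositions.

\begin{propos}\label{p.smooth}
A holomorphic vector field on $D$ that is complete in real time and bounded by a power of $1/\delta$ is smooth on $\bar D$.
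\end{propos}

By \eqref{e.b} this applies to $iX$ when $X$ is positive. Thus the positive fields are exactly the holomorphic fields, smooth on $\bar D$, for which $Xr$ is real and nonnegative on $\del D$. They form a closed convex cone $\mathcal C$ in a finite-dimensional space, and $\mathcal C$ is invariant under $\Aut(D)$. By Liouville's theorem, $Xr\not\equiv0$ on $\del D$ if $X\neq0$.

Let $A=A(X)$ be the zero set of $X\in\mathcal C$ in $\bar D$. By \eqref{e.decay}, $A=\bigcap_{\tau>0}S_\tau(\bar D)$. So $A$ is nonempty and connected, and $S_\tau(\bar D)$ shrinks to $A$.

\begin{propos}\label{p.exist}
If $\Aut(D)$ is noncompact, there is a positive field $X\ne0$ without isolated zeros in $D$. If $\phi$ is a limit map of a one-parameter group that is smooth on $\bar D$, then $X$ can be chosen with $X\phi=0$.
\end{propos}

\begin{propos}\label{p.free}
Let $X$ be positive without zeros in $D$, and suppose that $D$ is not biholomorphic to any $E_m$. Then $A=\{a\}$ with $\dv X(a)=-\mu<0$, and:
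\begin{enumerate}
\item[(i)] the group $\{S_{it}\}$ has a nonconstant limit map;
\item[(ii)] $|\det S_\tau'(q)|=e^{-\mu\tau+o(\tau)}$ as $\tau\to+\infty$, for every $q\in D$;
\item[(iii)] every bounded holomorphic function $\phi$ on $D$ with $X\phi=0$ is constant.
\end{enumerate}
\end{propos}

\begin{propos}\label{p.fixed}
Let $X\ne0$ be positive with a zero in $D$. Then $\dv X<0$ on $A$, and $A\cap D$ is either one point or a curve. Suppose it is a curve and the centralizer of $X$ in $\Aut(D)$ is noncompact. Then there is a positive field without zeros in $D$ whose flow $S^\flat_\tau$ satisfies $|\det(S^\flat_\tau)'(q)|\gtrsim\tau^{-5}$ for some $q\in D$ and all $\tau\ge1$.
\end{propos}

\begin{proof}[Proof of Theorem~\ref{t.1}]
Suppose that $\Aut(D)$ is noncompact and that $D$ is not biholomorphic to any $E_m$. Propositions~\ref{p.free} and~\ref{p.fixed} give two facts:
\begin{enumerate}
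\item[(a)] every nonzero positive field has negative divergence at all its zeros;
\item[(b)] a positive field whose zero set in $D$ is a curve has compact centralizer.
\end{enumerate}

There is a positive field $X$ whose zero set in $D$ is a curve. To see this, take the field given by Proposition~\ref{p.exist}. If it has no zeros in $D$, apply Proposition~\ref{p.exist} again to the limit map in Proposition~\ref{p.free}(i). By (iii), the new field has zeros in $D$, and they are not isolated.

Fix a zero $q\in D$ of $X$. Suppose that $\|\gamma_{j*}X\|\to\infty$ for some $\gamma_j\in\Aut(D)$. Then a limit of $\gamma_{j*}X/\|\gamma_{j*}X\|$ is a nonzero positive field that vanishes, together with its divergence, at a limit point of $\gamma_j(q)$. This contradicts (a). So $\Aut(D)$ acts on the span of the orbit of $X$ as a bounded linear group. Averaging over its closure gives an invariant field $X_0\in\mathcal C$, and $X_0\neq0$ because $\int_{\del D}X_0r>0$.

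If $X_0$ has a single zero in $D$, then $\Aut(D)$ fixes it and is compact. If its zero set in $D$ is a curve, we contradict (b). If it has no zeros in $D$, then the flow of $iX_0$ is noncompact by (i) and commutes with $X$. This contradicts (b) again.
\end{proof}

The remaining sections contain the proofs of the propositions.

\section{Proof of Proposition~\ref{p.smooth}}

Let $V$ be the field, $T_t$ its flow, and $|V|\lesssim\delta^{-M}$. We first show that the distributional boundary value of $\Re(Vr)$ is zero.

The operators $T_t^*h=(h\circ T_t)\det T_t'$ are unitary on the Bergman space. So $\langle T_t^*h,k\rangle=\langle h,T_{-t}^*k\rangle$ for holomorphic polynomials $h,k$. Following Bell \cite{Be}, write $k=k_N+\sum\del\beta_i/\del z_i$, where the $\beta_i$ are smooth and vanish on $\del D$, and $k_N=O(\delta^N)$. If $f$ is holomorphic of polynomial growth and $N$ is large, then
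$$
\int_Df\,\bar{k_N}=\lim_{s\to0}\int_{r>s}f\,\bar k.
$$
We may differentiate $\langle T_t^*h,k_N\rangle$ under the integral at $t=0$. Indeed, where $\delta\ge C|t|^{1/(M+1)}$ the difference quotient of $T_t^*h$ is bounded by a fixed power of $1/\delta$, and the rest of $D$ contributes $o(t)$ by the Cauchy--Schwarz inequality. Treating the other side in the same way, we get
$$
\lim_{s\to0}\int_{r>s}\Big(\dv(hV)\,\bar k+h\,\bar{\dv(kV)}\Big)=0.
$$
By Stokes' theorem, the boundary value of $\Re(Vr)$ annihilates all products $h\bar k$. These span a dense subspace of $C^\infty(\del D)$, so it is zero.

Let $L=r_w\del_z-r_z\del_w$, and let $\nu$ be a smooth $(1,0)$ field with $\nu r=1$ near $\del D$. On $\del D$ write $V=g\nu+vL$ with distributions $g=Vr$ and $v$. The wave front set of a holomorphic boundary value lies in one half of the characteristic line bundle of $\del D$ (see \cite{BER}), and conjugation exchanges the two halves. Since $\bar g=-g$, the distribution $g$ is smooth.

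Differentiating the coefficients of $L$ gives $\bar L(L)=cL+J\nu$, with $c$ smooth and $J$ smooth and real. The equation $\bar L(V)=0$ now shows that
\begin{equation}\label{e.sys}
\bar Lv+cv\in C^\infty(\del D),\qquad Jv\in C^\infty(\del D).
\end{equation}

We finish with a weight, as in Kohn \cite{K}. Let $\lambda=|z|^2+|w|^2$, $v_t=e^{t\lambda/2}v$ and $P=\bar L+c-\frac t2\bar L\lambda$. By \eqref{e.sys}, $Pv_t$ and $Jv_t$ are smooth. We have $P^*=-L-\frac t2L\lambda+c'$ with $c'$ independent of $t$, and a direct computation gives
$$
[P^*,P]=t|L|^2-cP^*-\bar cP+J\Big(\nu-\bar\nu+\tfrac t2(\nu+\bar\nu)\lambda\Big)+c''.
$$
Here $c''$ is a function independent of $t$, and $\nu-\bar\nu$ is tangential. Since $\|Pf\|^2=\|P^*f\|^2+\langle[P^*,P]f,f\rangle$, we obtain for $f\in H^1(\del D)$
\begin{equation}\label{e.apriori}
t\|f\|^2\le C\big(\|Pf\|^2+\|Jf\|_1^2+\|f\|^2\big)+C_t\|Jf\|^2,
\end{equation}
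with $C$ independent of $t$.

Suppose that $v\in H^{s-1}$, and put $f=\Lambda_\e v_t$, where $\Lambda_\e=(1+\Delta)^{s/2}(1+\e\Delta)^{-1}$ and $\Delta\ge0$ is a Laplacian on $\del D$. If $Q$ is a differential operator of order $l$, then $[Q,\Lambda_\e]\Lambda_\e^{-1}$ has order $l-1$, uniformly in $\e$. The parameter $t$ enters $P$ only in the term of order zero. Hence
$$
\|Pf\|+\|Jf\|_1\le C_s\|f\|+C_{s,t},\qquad\|Jf\|\le C_{s,t},
$$
with $C_s$ independent of $t$ and $\e$. For large $t$, \eqref{e.apriori} bounds $\|f\|$ uniformly in $\e$, so $v\in H^s$. By induction $V$ has smooth boundary values. Being their Poisson integral, it is smooth on $\bar D$. \qed

\section{Proof of Proposition~\ref{p.exist}}

Let $\gamma_j\in\Aut(D)$ converge to a limit map $\phi$. We pass to subsequences without comment. Put $\e_j=\min_{K_0}d\circ\gamma_j$. Apply the Harnack and Hopf inequalities to $-u\circ\gamma_j/\e_j^\eta$, and apply \eqref{e.seg} and Cauchy's estimate to $\gamma_j^{-1}$. This gives
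\begin{equation}\label{e.harn}
d\circ\gamma_j\gtrsim\e_j\delta^{1/\eta},\qquad
\delta\circ\gamma_j\gtrsim\e_j\delta^{1+1/\eta},\qquad
\e_j\|(\gamma_j')^{-1}\|\lesssim\delta^{-1/\eta}.
\end{equation}
Moreover, $(\delta\circ\gamma_j/\e_j)^\eta$ is bounded in $L^1_{loc}$. In particular $\e_j\to0$.

\begin{lem}\label{l.trans}
Let $e$ be a vector field defined near $\phi(K)$ for every compact $K\subset D$. Suppose that $e$ is holomorphic in $D$, smooth up to $\del D$, and that $er>0$ on $\phi(D)$. Let $\Theta_\sigma$ be its flow. Then $\e_j\gamma_j^*e$ converges to a positive field $X\ne0$ without isolated zeros. We have $X\phi=0$, and the flow of $X$ is
$$
S_\tau=\lim\gamma_j^{-1}\circ\Theta_{\tau\e_j}\circ\gamma_j.
$$
If $e$ is multivalued with constant positive multipliers, the same holds on the corresponding covering of $D$.
\end{lem}

\begin{proof}
The fields $\e_j\gamma_j^*e$ are locally bounded by \eqref{e.harn}. They have no zeros, so their limit $X$ has no isolated zeros. They send $\gamma_j$ to $\e_je\circ\gamma_j\to0$, so $X\phi=0$. Locally uniformly,
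$$
r\circ\Theta_{\tau\e_j}\circ\gamma_j=r\circ\gamma_j+2\e_j\Re\tau\,(er)\circ\phi+o(\e_j).
$$
By \eqref{e.harn}, the flows $S_{j,\tau}=\gamma_j^{-1}\circ\Theta_{\tau\e_j}\circ\gamma_j$ are therefore defined, for large $j$, on any compact part of a fixed neighbourhood of $D\times\{\Re\tau\ge0\}$. By Hurwitz's theorem their limit $S_\tau$ has nonvanishing Jacobian. So $S_\tau$ is open, it takes values in $D$, and it is the flow of $X$.

Suppose that $X=0$, and let $K$ be a ball slightly larger than $K_0$. For fixed $\tau>0$ and large $j$ we have $S_{j,\tau}(K)\supset K_0$. Hence $\delta\circ\gamma_j\ge c\tau\e_j$ on $K_0$, with $c$ independent of $\tau$. For large $\tau$ this contradicts the definition of $\e_j$. The same proof works on a covering.
\end{proof}

Suppose that $\phi$ is nonconstant, and let $L$ be the leaf containing $\phi(D)$. As $L$ is an open Riemann surface, there is a holomorphic map $e_0:L\to\cx^2$ transversal to $L$. Then $(l,w)\mapsto l+we_0(l)$ defines coordinates near every compact part of $L$, in which
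$$
r=\Re(w\,n(l))+O(|w|^2),\qquad n\ne0.
$$
We call $\phi$ \emph{harmonic} if it is constant or if $\arg n$ is harmonic on $\phi(D)$. Half-plane bundles of this kind also appear in \cite{L2}. Proposition~\ref{p.exist} follows from the next two lemmas.

\begin{lem}\label{l.harm}
If $\phi$ is harmonic, there is a positive field $X\neq0$ on $D$ without isolated zeros such that $X\phi=0$.
\end{lem}

\begin{proof}
If $\phi$ is constant, apply Lemma~\ref{l.trans} with a constant field $e$. Otherwise there is a multivalued holomorphic function $m$ on $\phi(D)$ with $mn>0$, and we take $e=m(l)\del_w$. The multipliers define a character $\chi:\pi_1(D)\to\rl_+$. We obtain $X$ on the covering $D_0$ associated with $\ker\chi$, and deck transformations multiply $X$ by $\chi$. It remains to show that $\chi\equiv1$. Suppose it is not.

\emph{Step 1: $D$ is a half-plane bundle.} Suppose that the closure of $\{S_{it}\}$ in $\Aut(D_0)$ is a torus. Any generator $Y$ of this torus annihilates $\phi$ and commutes with $X$. So $Y=\kappa X$, with $\kappa$ meromorphic and constant along orbits. By Liouville's theorem $\kappa$ is purely imaginary, hence constant. Thus $S_{it}$ is periodic, and conjugation by deck transformations gives $\chi\equiv1$.

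So $\{S_{it}\}$ is a closed noncompact group. It acts properly, and $X$ has no zeros. If $q_k$ and $S_{\tau_k}q_k$ both converge in $D_0$, then $\Re\tau_k$ is bounded by \eqref{e.decay}, and then $\Im\tau_k$ is bounded by properness. Hence the orbit space is a Riemann surface and the orbits are half-planes. The deck group acts freely and properly on the orbit space, because $\phi$ lifts to an equivariant map from it to a covering of $\phi(D)$.

Let $\Omega$ be the quotient. Then $\Gamma=\pi_1(\Omega)=\pi_1(D)$ is finitely generated and nontrivial. The bounded nonconstant map $\phi$ factors through $\Omega$, so $\Omega$ is covered by the disc $\Delta$. It is not a punctured disc, for then $\phi$ and $\arg n\circ\phi$ would extend across the puncture and $\chi$ would be trivial. Solving a Cousin problem on $\Delta$, we identify the universal covering $p:\tilde D\to D$ with
$$
\tilde D=\{(z,w)\in\Delta\times\cx:\Re w>P(z)\},\qquad X=\del_w,
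$$
where $P$ is upper semicontinuous. An element $\beta\in\Gamma$ acts by $(z,w)\mapsto(\beta z,\,c_\beta w+h_\beta(z))$, where $c_\beta=\chi(\beta)^{\pm1}$.

Let $\hat P$ be the largest subharmonic minorant of $P$. Holomorphic maps on $\tilde D$ extend to $\{\Re w>\hat P\}$ \cite{Br}, with values in the same closed convex hull. Since $p$ is bounded and $\del_wp\ne0$, the function $\hat P$ is locally bounded.

\emph{Step 2: normalization.} Let $\psi_j=(f_j,g_j)\in\Aut(\tilde D)$ be lifts of $\gamma_j^{-1}$. Fix $q\in\tilde D$ and generators $\beta_i$ of $\Gamma$. The elements $\psi_j\beta_i\psi_j^{-1}$ generate $\Gamma$, and they send $f_j(q)$ to $f_j(\beta_iq)$, which is at bounded hyperbolic distance. Far out in a funnel of $\Omega$, loops of bounded length are trivial. Far out in a cusp, they generate $\Gamma$ only if $\Omega$ is a punctured disc. So we can choose the lifts so that $f_j$ converges to a map $f:\tilde D\to\Delta$.

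By discreteness we may assume that $\psi_j\beta_i\psi_j^{-1}$ does not depend on $j$. Thus there are $\beta,\beta'\in\Gamma$ with $\psi_j\circ\beta'=\beta\circ\psi_j$ and $c_\beta\ne1$. As $\beta$ has no fixed point in $\Delta$, the map $f$ is nonconstant.

Let $\hat b=\Re w-\hat P$ and $b_j=\hat b(\psi_j(q))$. Let $G_j$ be the extension of $\gamma_j\circ p$ to $\{\hat b>0\}$, so that $G_j\circ\psi_j=p$.

Suppose that $b_j\approx1$. Then $\Re g_j$ is locally bounded below and is bounded at $q$, so $g_j-g_j(q)$ is locally bounded. The relation $g_j(\beta'q)=c_\beta g_j(q)+h_\beta(f_j(q))$ shows that $g_j(q)$ is bounded. Thus $\psi_j'(q)$ is bounded. On the other hand $\del_wG_j\to0$ on $\tilde D$, because $X\phi=0$. Vitali's theorem on the half-planes $\{z=f_j(q),\ \hat b>0\}$ gives $\del_wG_j(\psi_j(q))\to0$. This contradicts $G_j\circ\psi_j=p$.

If $b_j\to\infty$, put $U=\Delta$ and $h=0$. If $b_j\to0$, the positive plurisuperharmonic functions $\hat b\circ\psi_j=\Re g_j-\hat P\circ f_j$ tend to $0$ in $L^1_{loc}$. Hence $\hat P$ is harmonic on $f(\tilde D)$. In that case let $U$ be the universal covering of $f(\tilde D)$, and let $h$ be holomorphic on $U$ with $\Re h=\hat P$.

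In both cases, for suitable real $t_j$, the maps
$$
\big(f_j,\ (g_j-h\circ f_j-it_j)/b_j\big),\qquad(z,\omega)\mapsto G_j\big(z,\ h(z)+b_j\omega+it_j\big)
$$
converge. Since $U\times\{\Re\omega>0\}$ is a bidisc, their limits are holomorphic maps
$$
F:\tilde D\to\Delta^2,\qquad G:\Delta^2\to\bar{{\rm conv}\,D},\qquad G\circ F=p.
$$

\emph{Step 3: contradiction.} We use the scaling argument behind the Wong--Rosay theorem. Choose a boundary point near which $D$ is strictly convex and coincides with its convex hull. In affine coordinates centred there, the dilations $\Lambda_s(z,w)=(z/\sqrt s,\,w/s)$ carry both $D$ and its convex hull to domains converging to $B=\{\Re w>Q(z)\}$. Here $Q$ is a positive definite real quadratic form, so $B$ is biholomorphic to the ball. All the dilated domains lie in some $\{\Re w>c|z|^2\}$.

Regard $F$ as a map on $D$ near this point, and let $A_s\in\Aut(\Delta^2)$ send $F(0,s)$ to $0$. The maps $A_sF\Lambda_s^{-1}$ and $\Lambda_sGA_s^{-1}$ have limits $B\to\Delta^2$ and $\Delta^2\to B$ whose composition is the identity of $B$. By the identity theorem they are mutually inverse. This is impossible.
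\end{proof}

\begin{lem}\label{l.nonharm}
If some limit map is not harmonic, there is a noncompact one-parameter subgroup of $\Aut(D)$ that is smooth on $\bar D$. Every limit map of a one-parameter group that is smooth on $\bar D$ is harmonic.
\end{lem}

\begin{proof}
Let $\phi$ be non-harmonic. The functions $w_j=w\circ\gamma_j$ do not vanish, and $|\arg(w_j\,n\circ\phi)|\le\pi/2+o(1)$. By Harnack's inequality $w_j/|w_j(q)|$ converges to a nowhere vanishing function $W_0$.

If $|w_j(q)|/\e_j\to\infty$, the $L^1$ bound after \eqref{e.harn} gives $\Re(W_0\,n\circ\phi)=0$. Then $\phi$ would be harmonic. So, by \eqref{e.harn}, we have $w_j/\e_j\to W$ with $\Re\lambda>0$, where $\lambda=W\,n\circ\phi$.

The dilations $(l,w)\mapsto(l,e^tw)$ therefore map $\gamma_j(K)$ into $D$ for $K$ compact, $t$ bounded and $j$ large. As in Lemma~\ref{l.trans}, $\gamma_j^*(w\del_w)$ converges to a complete field $V$ with
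\begin{equation}\label{e.V}
V\phi=0,\qquad VW=W.
\end{equation}
These equations determine $V$, and they show that its flow is noncompact.

We check that $V$ has polynomial growth. Complex tangential discs of radius $\approx\e_j^{1/2}$ centred at $\gamma_j(q)$ lie in $D$. So the limit of $\e_j(\gamma_j')^{-1}$ annihilates the tangent line of $L$, and \eqref{e.harn} gives $|V|\lesssim|\lambda|\,\delta^{-1/\eta}$. On a ball $B(q,c\delta(q))$ the map $\phi$ has small oscillation. There, in suitable unitary coordinates, $\lambda$ is the product of $r_w\circ\phi$ and a holomorphic function with bounded argument. Hence $|\nabla\log\lambda|\lesssim1/\delta$, and $\lambda$ grows at most polynomially. By Proposition~\ref{p.smooth}, $V$ is smooth on $\bar D$. This proves the first statement.

Now let $\gamma_j=T_{t_j}$, where $T_t$ is a group smooth on $\bar D$, and suppose that $\phi$ is not harmonic. Since $T_s\circ\phi=\phi\circ T_s$, the map $T_s$ preserves $L$ and multiplies $w$ by $a_s(l)+O(w)$, for some function $a_s$. Hence $W\circ T_s=(a_s\circ\phi)W$, and \eqref{e.V} gives $T_s^*V=V$. Thus $V\circ\gamma_j=\gamma_j'V$. Passing to the limit, we get
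$$
V\circ\phi=0,\qquad\e_j^{-1}(Vw)\circ\gamma_j\to W.
$$
So $V=0$ and $\dv V=1$ on $\phi(D)$, hence on $L$ and on its closure $\bar L$.

At every point of $\bar L$, the derivative $V'$ vanishes on the complex tangent and has the eigenvalue $1$ on a transversal complex line. The strong unstable manifold of such a point therefore meets $D$. So every point of $\bar L$ is the limit, as $t\to-\infty$, of an orbit of $V$ in $D$. A limit map of the flow of $V$ for $t\to-\infty$ thus takes every value in $\bar L$. Its image lies in a single leaf, so $\bar L=L$. Then $|z|^2+|w|^2$ attains its maximum on $L$, which is impossible.
\end{proof}

\section{Proof of Proposition~\ref{p.free}}

Write $X=F\del_z+G\del_w$ in local coordinates centred at a zero $a\in\del D$. Since $Xr\ge0$ on $\del D$ and $Xr(a)=0$, the range of $X'(a)$ lies in the complex tangent. So the eigenvalues of $X'(a)$ are $0$ and $\dv X(a)$.

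Holomorphic functions on $D$ do not all extend across $a$. Otherwise the maps $S_{it}$ would be uniformly bounded near $a$, and $X$ would be linearizable with $X'(a)$ diagonalizable and nonzero. Then $X$ would vanish on a curve transversal to $\del D$, and hence somewhere in $D$. In particular,
\begin{equation}\label{e.da}
d(Z)\le|Z-a|\quad\text{for $Z$ near $a$.}
\end{equation}

If $a$ is of infinite type, then in adapted coordinates
\begin{equation}\label{e.G0}
G(z,0)=O(|z|^{N-1}).
\end{equation}
This holds because $G(z,0)n(z)$ is real up to that order, while its lowest order term is holomorphic.

If $\dv X\not\equiv0$ on $A$, we choose $a\in A$ with $\dv X(a)\ne0$. Otherwise we choose $a\in A$ farthest from the origin of $\cx^2$. In the latter case the maximum principle gives:
\begin{equation}\label{e.extreme}
\text{no nonconstant holomorphic map into $A$ takes the value $a$.}
\end{equation}

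\subsection*{Case 1: $a$ is of infinite type and $\dv X(a)=0$}
We show that this case does not occur.

First, $X$ vanishes on the formal curve. We have $F=O(|z|^2+|w|)$ and $G=O(|zw|+|w|^2+|z|^{N-1})$. For small $s$, orbits starting in $\{|z|\le s,\ w=s\}$ stay in $\{|z|\le\sqrt s,\ |w-s|\le s/4\}\subset D$ for $|\tau|\le cs^{-1/2}$. So $b\gtrsim s^{-1/2}$ at these starting points.

The disc $\{|z|\le s^{2/N},\ w=s\}$ lies in $D$. By superharmonicity, $b\gtrsim s^{-1/2}/\log(1/s)$ on the circle $|z|=s^{2/N}/2$. Now \eqref{e.b} gives $F(z,0)=O(|z|^{N/5})$. Since $N$ is arbitrary, $X$ vanishes on the formal curve.

For any $M$ we can therefore choose $N$ so that, on $\del D$,
$$
Xr=\tfrac i2\,y\,G_w(z,0)+O(y^2+|z|^M),\qquad y=\Im(wn).
$$
This is nonnegative for both signs of $y$. Hence
\begin{equation}\label{e.G1}
G_w(z,0)=O(|z|^{M/2}).
\end{equation}

The next lemma handles the flat terms that formal computations cannot see.

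\begin{lem}\label{l.carl}
Let $\omega$ be holomorphic in $D$ near $a$ and smooth up to $\del D$. Suppose that $\omega$ vanishes on the formal curve and that $d\omega(a)\ne0$. Then in the coordinates $(z,\omega)$ we have $\del_\omega F(z,0)=O(|z|^2)$.
\end{lem}

\begin{proof}
Extend all functions smoothly across $\del D$, and multiply $\omega$ by a constant so that $D=\{\Re\omega>g(z,\Im\omega)\}$ with $dg(0)=0$. Write $X=F\del_z+G\del_\omega$. Put $g_0(z)=g(z,0)$, $F_l(z)=\del_\omega^lF(z,0)$ and $G_l(z)=\del_\omega^lG(z,0)$. By the preceding discussion, $g_0,F_0,G_0,G_1$ are flat at $0$. The point $(z,0)$ is within $|g_0(z)|$ of $\bar D$. So all antiholomorphic derivatives of $F$ and $G$ at this point are $O(|g_0(z)|^4)$.

If $g_0\equiv0$ near $0$, then $\{\omega=0\}$ is a holomorphic disc in $\del D$. On it $F_0$ and $G_0$ are holomorphic and flat, hence zero. This contradicts \eqref{e.extreme}.

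So fix a small $\rho>0$, and let
$$
m_k=\max_{|z|\le\rho}\frac{|g_0(z)|}{|z|^k}
$$
be attained at $z_k\neq0$. Then $m_k\rho^k\to\infty$ and $z_k\to0$. Put $s_k=|g_0(z_k)|$. The first order condition at the maximum gives
\begin{equation}\label{e.grad}
|\del_zg_0(z_k)|=\frac{k\,s_k}{2|z_k|}.
\end{equation}

Let $f$ be one of $F_0,G_0,G_1$. The Cauchy--Pompeiu formula for the smooth function $f/z^{4k}$ gives $|f/z^{4k}|\lesssim\rho^{-4k}+m_k^4$ on $|z|\le\rho/2$, uniformly in $k$. Hence $|f(z_k)|\lesssim s_k^4$.

Consider the two boundary points $(z_k,\omega)$ with $\Im\omega=0$ and $\Im\omega=s_k$. At both, $|\omega|\approx s_k$, $G=O(s_k^2)$ and $F=F_1(z_k)\omega+O(s_k^2)$. Taking $r=\Re\omega-g$, we find
$$
Xr=-F_1(z_k)\,\del_zg_0(z_k)\,\omega+O(s_k^2).
$$
This is real at both points, and the two values of $\omega/s_k$ are uniformly independent over $\rl$. So $|F_1(z_k)\del_zg_0(z_k)|\lesssim s_k$. By \eqref{e.grad}, $|F_1(z_k)|\lesssim|z_k|/k$. The Taylor series of $F_1$ at $0$ is holomorphic, so its constant and linear terms vanish.
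\end{proof}

If $F_w(0)\ne0$, the lemma with $\omega=F$ gives a contradiction. Hence
$$
X=(Ezw+cw^2)\del_z+\alpha w^2\del_w+O(|Z|^3),
$$
and $\alpha\le0$ because $Xr\ge0$.

Suppose that $\alpha=0$, and fix $K$. By \eqref{e.G0} and \eqref{e.G1}, the orbit of $(0,w_0)$, where $|w_0-s|\le s/4$, satisfies $z=O(s)$ and $w-w_0=O(s^2)$ for $|\tau|\le K/s$. So $b(0,w_0)\ge K/s$ for small $s$, contrary to \eqref{e.julia}. We may therefore scale $X$ so that $\alpha=-1$.

If $\Re E<0$, then $\omega=\dv X=(E-2)w+\cdots$ satisfies the hypotheses of the lemma, which gives $E=0$. Thus $\Re E\ge0$, and a linear change of $z$ makes $c=0$.

For $|z|\le|w|$ the orbits satisfy $dz/dw=-Ez/w+O(w)$. Solve this equation along the real axis, upwards from the initial value $z(w_k)=0$, and let $w_k\to0^+$. Since $\Re E\ge0$, we get in the limit a solution $z(w)=O(w^2)$ on an interval $(0,w_0]$. Its graph lies in $D$ and has the form $S_{\tau(w)}(q)$, where $\Re\tau(w)\to+\infty$ as $w\to0$. Along it,
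$$
|\det S_\tau'(q)|=\Big|\exp\int\dv X\,d\tau\Big|\approx w^{2-\Re E},\qquad
|S_\tau'(q)X(q)|=|X(S_\tau q)|\lesssim w^2.
$$
Hence $\|S_\tau'(q)\|\gtrsim w^{-\Re E}\gtrsim1$. A limit of the maps $S_{\tau(w)}$ is thus nonconstant, takes values in $A$, and sends $q$ to $a$. This contradicts \eqref{e.extreme}.

\subsection*{Case 2: $\dv X(a)=-\mu\ne0$}
Choose linear coordinates with $X'(a)={\rm diag}(-\mu,0)$ and $r_w(a)>0$. Near $a$, the set $C=\{F=0\}\cap\bar D$ is a holomorphic curve with smooth boundary, transversal to $\del D$, and parametrized by $w$.

On $\del C$ we have $Gr_w\ge0$. Multiply $G|_C$ by a smooth nonvanishing holomorphic function whose argument on $\del C$ is that of $r_w$, and apply the Schwarz reflection principle in a uniformizing coordinate. As $G\not\equiv0$ on $C$, we get $G|_C\sim c(-w^2)^k$ with $c>0$ and $k\ge1$. So $a$ is an isolated zero, and $A=\{a\}$. The flow then shows that $\bar D$ is contractible.

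Let $\nu$ be a smooth field that points into $D$ along $\del D$ and equals $\del_w$ near $a$. For small $\e>0$ the field $X+\e\nu$ points inward. Its zeros are the points of $C$ where $G=-\e$. There are $k$ of them, each of positive index. By the Poincar\'e--Hopf theorem $k=1$, and we scale $X$ so that $c=1$. In particular,
\begin{equation}\label{e.low}
|X(Z)|\gtrsim|Z-a|^2\quad\text{near }a.
\end{equation}

If $a$ is of finite type, we pass to Case 3. Assume now that it is of infinite type. By the Poincar\'e--Dulac theorem, for every $N$ there are coordinates in which
$$
X=zf(w)\del_z+\beta(w)\del_w+O(|Z|^N),\qquad f(0)=-\mu.
$$
After a change of $w$, the curve $\del D\cap\{z=0\}$ is $\Re w=O(|w|^N)$. Since $Xr$ is real on this curve, $\beta=-w^2(1+i\kappa w+O(w^2))$ with $\kappa$ real.

By \eqref{e.G0} the formal curve is invariant under $X$, so it is $\{w=0\}$ up to order $N-1$. Thus \eqref{e.inf} holds with $N-1$ in place of $N$. Let $\theta=\arg n$ and $y=\Im(wn)$. On $\del D$,
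$$
Xr=\mu z\theta_z\,y+O(y^2+|z|^{N-2}).
$$
Nonnegativity gives $\theta=O(|z|^{N/2-1})$. Consequently, near $a$,
\begin{equation}\label{e.region}
D\supset\{|z|\le|w|^\e,\ \Re w\ge C|w|^2,\ w\neq0\},\qquad\e=O(1/N).
\end{equation}

Put $W=1/w$. For $|z|\le|w|$ the orbits satisfy
$$
\frac{dz}{dW}=\Big(-\mu+\frac EW+O(|W|^{-2})\Big)z+O(|W|^{2-N}),
$$
where $E$ does not depend on $N$. Take $N>|E|+4$ and $W=C_1+it$ with $C_1$ large. Let $t$ tend to $+\infty$ or to $-\infty$, choosing a direction in which $|e^{-i\mu t}|$ does not decrease. Integrating from infinity, we find a solution $z=O(|t|^{3-N})$. By \eqref{e.region}, the corresponding points $Z_t$ lie in $D$, and so do their orbits for $|\tau|\le1$.

We have $Z_t=S_{\tau(t)}(Z_{t_0})$, and $d\Re\tau/dt=O(t^{-2})$ because $\kappa$ is real. For $|t_0|$ large, therefore, $Z_t=T_t(q_t)$, where $T_t=S_{i\Im\tau(t)}$ is an automorphism and $q_t$ converges in $D$. Put $\Theta=|e^{-i\mu t}|\,|t|^{\Re E}$. Integrating $\dv X$ gives
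$$
|\det T_t'(q_t)|\approx\Theta\,t^{-2},\qquad T_t'(q_t)X(q_t)=X(Z_t)=O(t^{-2}).
$$
So $\|T_t'(q_t)\|\gtrsim\Theta$. These derivatives are bounded, so $\mu$ is real.

By \eqref{e.region}, $D$ contains a disc of radius $\approx|t|^{-\e}$ centred at $Z_t$ in the $z$-direction. Hence $|T_t'(q_t)^{-1}\del_z|\lesssim|t|^\e$, and
$$
\Theta^{-1}\approx\big|\det\big(T_t'(q_t)^{-1}\del_z,\ X(q_t)\big)\big|\lesssim|t|^\e.
$$
As $N$ is arbitrary, $\Re E\ge0$. Thus $\|T_t'(q_t)\|\gtrsim1$, while $T_t(q_t)\to a$. This proves (i).

Since $S_\tau(q)\to a$, integration of $\dv X$ proves (ii). The Jacobians there are bounded, so $\mu>0$.

Finally, let $\phi$ be bounded and holomorphic with $X\phi=0$. Then $d\phi$ is a multiple of $\det(X,\cdot)$, and invariance gives
$$
\frac{|d\phi(q)|}{|X(q)|}=|\det S_\tau'(q)|\,\frac{|d\phi(S_\tau q)|}{|X(S_\tau q)|}.
$$
The function $\tau\mapsto-u(S_\tau q)$ is positive and superharmonic on the half-plane, so $d(S_\tau q)\gtrsim\tau^{-1/\eta}$ for $\tau\ge1$. By Cauchy's estimate, \eqref{e.da} and \eqref{e.low}, the last quotient grows at most polynomially. So $d\phi(q)=0$ by (ii), which proves (iii).

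\subsection*{Case 3: $a$ is of finite type}
We show that $D$ is biholomorphic to some $E_m$, so that this case is excluded by hypothesis.

Use the coordinates \eqref{e.fin}. By \eqref{e.julia}, $X$ is not flat at $a$. Its part of lowest weight, multiplied by $i$, is tangent to the model $\Re w=H(z)$ and vanishes at $0$.

The fields tangent to the model and vanishing at $0$ are known (\cite{Ko} for $k>2$, \cite{CM} for $k=2$). They are the multiples of the dilation field, unless $k=2m$ and $H=c|z|^{2m}$. In that case they are spanned by the dilation field, the rotation $iz\del_z$, and the field $iX_1$ of weight $1$, where
$$
X_1=-w^2\del_w-\tfrac1m\,zw\del_z,
$$
together with two fields of weight $1/2$ if $k=2$.

The inequality $Xr\ge0$ excludes a dilation component and a leading part of weight $1/2$. Hence $H=c|z|^{2m}$. If $c<0$, the discs $\{|z|\le\rho,\ w=s\}$, $s\to0^+$, would extend all holomorphic functions across $a$. So we may take $c=1$.

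If $\dv X(a)=0$, the leading part of $X$ is a nonzero multiple of $X_1$. Otherwise it is $-\mu z\del_z$ with $\mu>0$. In that case consider the formal Jordan decomposition of $X$. Both parts, multiplied by $i$, are tangent to $\del D$, and the nilpotent part is nonzero by Case 2. Its leading part commutes with $z\del_z$, so it is a multiple of $X_1$.

In either case there is a formal field tangent to $\del D$ with leading part $iX_1$. We claim that $\del D$ is then formally equivalent to
$$
Q=\{r_0=0\},\qquad r_0=\Re w-|z|^{2m}.
$$
Such statements belong to normal form theory \cite{Ko}. We give a direct proof.

Let $r=r_0-R+\cdots$, with $R$ homogeneous of weight $\nu>1$. The monomials $z^\alpha\bar z^\beta w^j\bar w^l$ with $\min(\alpha,\beta)<m$ form a basis of the polynomials on $Q$. Let $\mathcal T$ be the complex span of the restrictions to $Q$ of $Yr_0$ and $\bar{Yr_0}$, where $Y$ runs over holomorphic polynomial fields. If $R\in\mathcal T$, then $R$ can be removed by a change of coordinates of positive weight. The space $\mathcal T$ is spanned by the basis monomials with
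$$
\beta=0,\ l\le1,\qquad\text{or}\qquad(\alpha,\beta,l)=(m-1,m,0),
$$
and by their conjugates.

Since $X_1r_0=|w|^2/2-wr_0$, the tangency equation in weight $\nu+1$ says that $\mathcal DR\in\mathcal T$, where $\mathcal D=X_1-\bar{X_1}+w-\bar w$. The operator $\mathcal D$ multiplies a basis monomial by
$$
(l-1+\beta/m)\,\bar w-(j-1+\alpha/m)\,w.
$$
It preserves $\mathcal T$ and the pair $(\alpha,\beta)$.

Suppose that $\beta\le\alpha$, so that $\beta<m$. For a monomial outside $\mathcal T$ we have $l-1+\beta/m\ne0$, and its product with $\bar w$ is again outside $\mathcal T$. Looking at the highest power of $\bar w$, we see that $\mathcal D$ is injective modulo $\mathcal T$ on this component. The case $\alpha\le\beta$ is symmetric. Hence $R\in\mathcal T$, and the claim follows by induction on $\nu$.

In the new formal coordinates $iX$ is tangent to $Q$, so it belongs to the algebra described above. If $k=2$ and $\mu\ne0$, an automorphism of $Q$ removes its part of weight $1/2$. After scaling $X$ and truncating the change of coordinates, we have for any $N$
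$$
r=r_0+O(|Z|^N),\qquad X=X_1-\mu z\del_z+O(|Z|^N),\qquad\mu\ge0.
$$
On $\bar D$ near $a$ we have $|z|^{2m}\lesssim|w|$. Put $W=1/w$ and $\zeta=zW^{1/m}$. For large $N$, a punctured neighbourhood of $a$ becomes a region $|W|>C$ in which
$$
D=\{\Re W-|\zeta|^{2m}>O(|W|^{-2})\},\qquad X=\del_W-\mu\zeta\del_\zeta+O(|W|^{-3}).
$$
In particular $a$ is an isolated zero, so $A=\{a\}$. For large $\tau>0$, the set $S_\tau(D)$ lies in this region, with $\Re W$ as large as we please.

Let $\sigma_\tau(\zeta,W)=(e^{-\mu\tau}\zeta,\,W+\tau)$ and $B=\{\Re W>|\zeta|^{2m}\}$. The error $O(|W|^{-3})$ is integrable along vertical lines. So
$$
\Phi=\lim_{t\to+\infty}\sigma_{-it}\circ S_{it}
$$
exists on $S_\tau(D)$, and it is close to the identity where $\Re W$ is large. Since the flows commute, the limit exists on all of $D$. By Hurwitz's theorem $\Phi$ is injective, and it maps $D$ into $B$.

The maps $S_{-it}\circ\sigma_{it}$ are defined on any compact subset of $B$ for large $t$. A limit $\Psi:B\to\bar D$ satisfies $\Psi\circ\Phi={\rm id}$. By Hurwitz's theorem $\Psi$ is open, so $\Psi(B)\subset D$ and $\Phi\circ\Psi={\rm id}$. Thus $D$ is biholomorphic to $B$, and hence to $E_m$. \qed

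\section{Proof of Proposition~\ref{p.fixed}}

Let $X(q_0)=0$ with $q_0\in D$. The matrices $e^{\tau X'(q_0)}$ are bounded for $\Re\tau\ge0$. So $X'(q_0)$ is diagonalizable with real eigenvalues $\le0$, and they are not both zero. If both are negative, then $q_0$ is an isolated zero and $A=\{q_0\}$.

Otherwise we scale $X$ so that the eigenvalues are $0$ and $-1$. Then $S_{2\pi i}={\rm id}$, and there is a Fourier expansion
$$
S_\tau=R+e^{-\tau}R_1+\cdots
$$
with coefficients holomorphic in $D$ and smooth on $\bar D$. We have $A=R(\bar D)$. The function $(\dv X)\circ R$ is holomorphic and real near $q_0$, so it is identically $-1$.

Near a point of $\del D$, the set $A$ lies in a transversal curve $C$ as in Case 2. By the open mapping theorem $R(D)\subset D$. So $\Sigma=A\cap D=R(D)$ is a connected Riemann surface, and $A=\bar\Sigma$ has smooth boundary and is transversal to $\del D$.

Let $\mathcal N\to\bar\Sigma$ be the line bundle of $(-1)$-eigenvectors of $X'$. The map $(R,R_1):\bar D\to\mathcal N$ is an embedding near $\bar\Sigma$, and it conjugates $S_\tau$ to multiplication by $e^{-\tau}$. Hence it embeds all of $\bar D$. It identifies $D$ with a disc bundle over $\Sigma$, on which the centralizer of $X$ acts by bundle maps.

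Suppose that the centralizer is noncompact. It acts properly on the bordered surface $\Sigma$. So $\Sigma$ is a disc, and some element $\gamma$ of the centralizer acts on it as a hyperbolic or parabolic map. Let $w:\Sigma\to\{\Re w>0\}$ be a uniformizing coordinate in which the iterates of $\gamma$ converge to $0$. Let $\zeta$ be a fibre coordinate, smooth up to the boundary near $w=0$.

The fibre of $\bar D$ over $0$ is a point or a closed disc in $\del D$. Near it,
$$
D=\{\Re w>g(\zeta,\Im w)\}=\{|\zeta|<e^{-h(w)}\},
$$
where $g\ge0$ is smooth. The function $h$ is nonincreasing in $\Re w$, and $h(x)\le\log(1/x)+C$ for small $x>0$. Since $g$ is smooth and nonnegative, $\sqrt g$ is Lipschitz (Glaeser's inequality), say with constant $C_0$. It follows that, for small $x'\ge x>0$ and $2C_0|y|\le\sqrt x$,
\begin{equation}\label{e.transfer}
h(x+iy)\le h(x/4),\qquad h(4x')\le h(x'+iy).
\end{equation}

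Take $q\in\Sigma$ and write $w(\gamma^l(q))=w_l=x_l+iy_l$. Then $x_{l+1}\approx x_l$, and $2C_0|y_l|\le\sqrt{x_l}$ for large $l$. In the parabolic case this inequality is arranged by taking $\Re(1/w(q))$ large.

The numbers $h(x_l/4)+2\log x_l$ tend to $-\infty$. So we can choose $l_j\to\infty$ at which this sequence attains a new minimum. Using \eqref{e.transfer} and the monotonicity of $h$, we get for small $s>0$
\begin{equation}\label{e.record}
h(w_{l_j})-h(w_{l_j}+s)\le2\log(1+s/x_{l_j})+C.
\end{equation}

Apply Lemma~\ref{l.trans} to $\gamma_j=\gamma^{l_j}$ and $e=\del_w$. This is allowed, because the limit map takes values in the fibre over $0$, where $er>0$. We obtain a positive field $X^\flat\ne0$ whose flow $S^\flat_\tau$ consists of bundle maps. By \eqref{e.harn}, $\e_j\lesssim x_{l_j}$. So \eqref{e.record} shows that, for $\tau\ge1$, the map $S^\flat_\tau$ sends the fibre of $D$ over $q$ onto a disc whose radius is at least $c\tau^{-2}$ times that of the fibre containing it.

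If $X^\flat$ vanished on $\Sigma$, it would act on that fibre by $e^{-\mu\tau}$ with $\mu>0$, contrary to this bound. So $\e_j\approx x_{l_j}$, and $S^\flat_\tau$ acts on $\Sigma$ as the translation $W\mapsto W+\tau$ in some half-plane coordinate $W$. Thus $X^\flat$ has no zeros in $D$.

The point $S^\flat_\tau(q)$ is at distance $\approx\tau^{-1}$ from $\del\Sigma$, so the fibre over it has radius $\gtrsim\tau^{-1}$. The derivative of $S^\flat_\tau$ at $q$ is therefore $\gtrsim\tau^{-3}$ along the fibre, and it is $\approx\tau^{-2}$ along $\Sigma$. Hence $|\det(S^\flat_\tau)'(q)|\gtrsim\tau^{-5}$. This proves the proposition and completes the proof of Theorem~\ref{t.1}. \qed

\end{document}
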